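# The Manin–Peyre conjecture for varieties with a dense orbit of a split solvable group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Manin's conjecture, with Peyre's constant and adelic equidistribution, for every smooth projective variety over a number field on which a split solvable group has a dense orbit with connected stabilizers. We also count Campana and Darmon points on these varieties, for every height with rigid adjoint divisor. The main step is a rigidity theorem for random walks on adelic solvmanifolds whose steps are indexed by the primes.

## 1. Introduction

Let $F$ be a number field with adele ring $\mathbb A$. A *split solvable group* is a connected solvable linear algebraic $F$-group with a split maximal torus.

**Theorem 1.** *Let $X$ be a smooth projective $F$-variety of positive dimension. Suppose that a split solvable group $G$ acts on $X$ with a dense orbit $V=G\cdot o$, where $o\in X(F)$ has connected stabilizer. Then, for the height $H$ attached to any adelic metric on $-K_X$,*
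$$\#\{x\in V(F):H(x)\le B\}\sim\alpha(X)\,\tau(X(\mathbb A))\,B(\log B)^{\operatorname{rk}\operatorname{Pic}X-1},$$
*where $\alpha(X)$ and the Tamagawa measure $\tau$ are those of Peyre [P]. These points equidistribute in $X(\mathbb A)$ with respect to $\tau$.*

Since $X$ is rational, its Brauer group contributes no factor to Peyre's constant.

**Corollary 2.** *The Manin–Peyre asymptotic and equidistribution hold on a dense open subset of each of the following smooth projective varieties:*

1. *a spherical variety of a split reductive group, if the generic stabilizer in a Borel subgroup is connected;*
2. *a bi-equivariant compactification of any connected linear algebraic group with a split maximal torus;*
3. *a one-sided equivariant compactification of any split solvable group;*
4. *a variety on which a unipotent group has a dense orbit, such as a smooth Schubert variety or a Bott–Samelson variety of a split group.*

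Indeed, homogeneous spaces of split solvable groups have rational points. In (2), a product of two opposite Borel subgroups has a dense orbit, and the stabilizer is their intersection, which is connected. In (4), all closed subgroups are connected.

Theorem 3 below is more general. It treats every big line bundle with rigid adjoint divisor, and it includes Campana and Darmon points.

### Previous results

Manin's conjecture was known for flag varieties [FMT], toric varieties [BT], toric bundles over flag varieties [StT], and vector group compactifications [CLT]. It was also known for *bi-equivariant* compactifications of unipotent groups [ShT], for wonderful compactifications of semisimple groups [STT, GMO], and for certain homogeneous spaces with semisimple stabilizers [GO].

For noncommutative solvable groups acting on one side, the best results I know concern the two-dimensional $ax+b$ group over $\mathbb Q$. Tanimoto and Tschinkel [TT] treated it under conditions on the boundary, and Wang [W] completed the sufficiently split case. Blomer, Brüdern, Derenthal and Gagliardi [BBDG] began a program for spherical varieties, treating Fano threefolds and further examples of semisimple rank one.

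Semi-integral points have been counted on vector group compactifications by Pieropan, Smeets, Tanimoto and Várilly-Alvarado [PSTV] (Campana points) and by Ito [I] (Darmon points). There are also results for toric varieties [PS, SS], Heisenberg compactifications [X], and wonderful compactifications [CLTT].

Theorem 1 places no restriction on the dimension, the unipotent radical, the boundary, or the number field. The asymptotic formula of [I] is the special case of Theorem 3 in which $G=\mathbb G_a^n$ and the points are Darmon points.

Our method gives no error term and does not treat non-split tori. Several of the cited results are stronger in those respects.

Connectedness of the stabilizer cannot be dropped. On $\operatorname{Hilb}^2(\mathbb P^1\times\mathbb P^1)$, a Borel subgroup of $\mathrm{PGL}_2^2$ has a dense orbit with stabilizer of order two, and a Zariski dense thin set must be removed [LR].

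### Method

Unfolding, as in [DRS, EM, GMO], turns counting into equidistribution on a compact adelic solvmanifold. Every limit measure is stationary for a random walk that takes one independent step at each prime. We show that stationarity forces invariance under the unipotent radical.

The induction follows Furstenberg's treatment of skew products [Fu]. We isolate individual primes by a Turán–Kubilius argument, as in the Daboussi–Kátai criterion [K]. The last case uses the quantitative Leibman theorem of Green and Tao [GT].

## 2. The general theorem

### Geometry

Write $G=U\rtimes T$. The image of the stabilizer in $T$ is a subtorus. Replacing $T$ by a complementary subtorus preserves transitivity on $V$. We may therefore assume that
$$V=G/I,\qquad I\subset U,\qquad T=\mathbb G_m^r.$$
Write $t$ for the projections of $G$ and $V$ to $T$. The variety $V\simeq T\times U/I$ is the product of a torus and an affine space. It carries a $G$-invariant volume form $\omega$, and $G\to V$ has an algebraic section.

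Let $D_\alpha$, $\alpha\in\mathcal A$, be the components of the divisor $X\setminus V$. They generate $\operatorname{Pic}X$, and the relations are the divisors of characters of $T$. They also generate the effective cone, by Borel's fixed point theorem applied to linear systems. Let $F_\alpha$ be the algebraic closure of $F$ in $F(D_\alpha)$.

For Theorem 3, assume that $\sum D_\alpha$ has strict normal crossings. Choose sets $M_\alpha\subset\mathbb Z_{\ge0}$ containing $0$, with least positive element $m_\alpha$, and put $\Delta=\sum(1-1/m_\alpha)D_\alpha$. Rational, Campana and Darmon points correspond respectively to
$$M_\alpha=\mathbb Z_{\ge0},\qquad M_\alpha=\{0\}\cup\mathbb Z_{\ge m_\alpha},\qquad M_\alpha=m_\alpha\mathbb Z_{\ge0}.$$

Let $L$ be a big adelically metrized line bundle with height $H$. Assume that, for some rational $a>0$,
$$aL+K_X+\Delta\sim_{\mathbb Q}E,$$
where $E$ is effective and *rigid*, meaning of Iitaka dimension zero. Then $E$ is $G$-stable, so $E=\sum e_\alpha D_\alpha$. Put
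$$\mathcal A_0=\{\alpha:e_\alpha=0\},\qquad b=|\mathcal A_0|-r=\operatorname{rk}\operatorname{Pic}(X\setminus E).$$
Let $\mathcal B$ index the geometric components of the $D_\alpha$ with $\alpha\in\mathcal A_0$. Rigidity gives:

> **(R)** A regular function on $V_{\bar F}$ with no pole along any $D_\beta$, $\beta\in\mathcal B$, is constant.

Define $l_\alpha$ by $a\sum l_\alpha D_\alpha+\operatorname{div}\omega+\Delta=E$, and set
$$\lambda_\alpha=m_\alpha\operatorname{ord}_{D_\alpha}(t)\in\mathbb Z^r=X_*(T),\qquad \mathbf h_\alpha=(\lambda_\alpha,m_\alpha l_\alpha)\in\mathbb R^{r+1}.$$
By (R), every nontrivial character of $T$ takes both signs on the $\lambda_\alpha$, $\alpha\in\mathcal A_0$. These vectors therefore generate $\mathbb R^r$ as a convex cone. Since $L$ is big, some linear form is positive on $(0,1)$ and on every $\mathbf h_\alpha$.

It follows that
$$\Pi:\mathbb R^{\mathcal A_0}\to\mathbb R^{r+1},\qquad (u_\alpha)\mapsto\sum u_\alpha\mathbf h_\alpha$$
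is surjective, is proper on the positive orthant, and maps an interior point of that orthant to $(0,1)$. The image of Lebesgue measure on the orthant has a density homogeneous of degree $b-1$. Let $c_0>0$ be its value at $(0,1)$.

### Measures

Fix a finite set $\Sigma$ of places, containing the infinite ones, outside which all these data have good reduction. In particular, outside $\Sigma$ the action extends to a smooth model with relative normal crossings boundary, the metric comes from the model, and $F$ and the $F_\alpha$ are unramified. Write $K_v=G(\mathcal O_v)$, and let $q_v$ be the residue cardinality.

For $v\notin\Sigma$, let $\mathbf 1_v(x)$ be the indicator of the condition that, for every $\alpha$, the intersection multiplicity of $x\in V(F_v)$ with $D_\alpha$ lies in $M_\alpha$. For $v\in\Sigma$, put $\mathbf 1_v=1$. Let $\mathcal M\subset V(F)$ be the set on which all the $\mathbf 1_v$ equal $1$.

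The representative $\sum l_\alpha D_\alpha$ of $L$ gives a factorization $H=\prod H_v$ on $V$. Use self-dual measures for the standard character $\psi$ of $\mathbb A/F$, and put
$$\tau_v=\mathbf 1_vH_v^{-a}|\omega|_v.$$
Let $\Lambda_v$ be the Euler factors of $\zeta_F^{-r}\prod_{\alpha\in\mathcal A_0}\zeta_{F_\alpha}$, and let $\Lambda^*_\Sigma$ be the leading coefficient at $1$ of $\prod_{v\notin\Sigma}\Lambda_v$. Define
$$\tau^\Sigma=\Lambda_\Sigma^*\prod_{v\notin\Sigma}\Lambda_v(1)^{-1}\tau_v,\qquad \tau_\Sigma=\prod_{v\in\Sigma}\tau_v,\qquad\tau=\tau_\Sigma\otimes\tau^\Sigma.$$
By (1) below, $\tau$ is a finite measure on $\prod_vV(F_v)$.

Embed $A=\mathbb R_{>0}^r$ diagonally in $T(F_\infty)$. The group $[T]=T(\mathbb A)/AT(F)$ is compact. For a character $\vartheta$ of $[T]$, put $\vartheta_\alpha=\vartheta\circ\lambda_\alpha\circ N_{F_\alpha/F}$. Let
$$\mathcal X=\{\vartheta:\vartheta_\alpha=1\text{ for all }\alpha\in\mathcal A_0\}.$$
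The $\lambda_\alpha$, $\alpha\in\mathcal A_0$, generate a subgroup of finite index, so some integer $m\ge1$ kills $\mathcal X$. By class field theory, the subgroup $\mathcal X_\Sigma$ of characters unramified outside $\Sigma$ is finite.

**Theorem 3.** *For every bounded continuous function $f$ on $V(F_\Sigma)=\prod_{v\in\Sigma}V(F_v)$,*
$$\sum_{x\in\mathcal M,\ H(x)\le B}f(x)=(c(f)+o(1))\,B^a(\log B)^{b-1},$$
*where*
$$c(f)=\frac{c_0}{a}\sum_{\vartheta\in\mathcal X_\Sigma}\int f(x_\Sigma)\,\vartheta(t(x))\,d\tau(x).$$
*If $f\ge0$ and $f(x)>0$ for some $x\in\mathcal M$, then $c(f)>0$.*

For almost every $x$, all but finitely many local factors of $\vartheta(t(x))$ equal $1$; see §3. Semi-integrality conditions at finite places of $\Sigma$, for any regular model, are locally constant and can be included in $f$.

*Proof of Theorem 1 from Theorem 3.* Take an equivariant log resolution $\widetilde X\to X$ that is an isomorphism over $V$. Let $L$ be the pullback of $-K_X$, and take $M_\alpha=\mathbb Z_{\ge0}$ and $a=1$. Then $E=K_{\widetilde X/X}$ is rigid and contains every exceptional divisor. Thus $\mathcal A_0$ indexes the boundary of $X$, and we have an exact sequence
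$$0\to X^*(T)\to\mathbb Z^{\mathcal B}\to\operatorname{Pic}X_{\bar F}\to0.$$
It identifies $\prod\Lambda_v$ with the Artin $L$-function of $\operatorname{Pic}X_{\bar F}$, so $\tau$ is Peyre's measure. Dualizing the corresponding sequence over $F$ gives $b=\operatorname{rk}\operatorname{Pic}X$ and $c_0=\alpha(X)$. Finally, class field theory and Shapiro's lemma give
$$\mathcal X=\ker\bigl(H^2(F,X^*(T))\to H^2(F,\mathbb Z^{\mathcal B})\bigr)=H^1(F,\operatorname{Pic}X_{\bar F}).$$
This group vanishes because $X$ is $F$-rational. Since $\Sigma$ can be arbitrarily large, equidistribution follows as well. ∎

## 3. Volumes

Put
$$h_v(x)=(-\log|t(x)|_v,\ \log H_v(x))\in\mathbb R^{r+1},\qquad h=\sum_v h_v.$$
For $v\notin\Sigma$, both $h_v$ and $\mathbf 1_v$ are $K_v$-invariant.

A point of $V(F_v)$ has *type $0$* if it lies in $V(\mathcal O_v)$. Let $D_\beta$ be a geometrically irreducible component of $D_\alpha\otimes F_v$, with $\alpha\in\mathcal A_0$. A point has *type $\beta$* if it meets $D_\beta$ with multiplicity exactly $m_\alpha$ and meets no other boundary component. The types over $\alpha$ correspond to the primes of $F_\alpha$ of relative degree one above $v$. On such a type, $h_v=\mathbf h_\alpha\log q_v$.

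On a residue disc, with local equations $z_i$ for the boundary among the coordinates, $\tau_v$ has density $\mathbf 1_v\prod|z_i|^{e_i-1+1/m_i}$. The set with prescribed multiplicities $n_i\ge m_i$ therefore has mass $O(q_v^{-\sum n_i(e_i+1/m_i)})$. The sum in the exponent equals $1$ for the types $\beta$, and is otherwise bounded below by a constant greater than $1$. With the Lang–Weil estimate, this gives $\delta\in(0,1/2)$ and $\varepsilon_0>0$ such that
$$\begin{gathered}\tau_v(\text{type }0)=(1-q_v^{-1})^r,\qquad \tau_v(\text{type }\beta)=q_v^{-1}+O(q_v^{-3/2}),\\ \int_{\text{no type}}e^{\varepsilon_0|h_v|}\,d\tau_v\ll q_v^{-1-\delta}.\end{gathered}\tag{1}$$

Characters in $\mathcal X_\Sigma$ are trivial on points that have a type. Borel–Cantelli therefore justifies the remark after Theorem 3.

This also proves the positivity assertion. The character sum in $c(f)$ is nonnegative. It equals $|\mathcal X_\Sigma|$ on the points that are close to a given $x\in\mathcal M$ at a sufficiently large finite set of places and have a type elsewhere. These points form a set of positive measure.

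From now on, $S$ denotes a finite set of places disjoint from $\Sigma$. Let $\tilde\tau^S$ be the restricted product of the measures $\tilde\tau_v=(1-q_v^{-1})^{-r}\tau_v$ over $v\notin\Sigma\cup S$. Let $\kappa_S$ be the residue at $1$ of $\zeta_F$ with the factors in $\Sigma\cup S$ removed.

**Lemma 4.** *We have $\tilde\tau^S\{|h-s|\le1\}\ll_S(1+|s|)^{b-1}$ for $s\in\mathbb R^{r+1}$. For $\Theta\in C_c(\mathbb R^{r+1})$ and a character $\vartheta$ of $[T]$,*
$$(\log B)^{1-b}\int\vartheta(t(x))\,\Theta\bigl(h(x)-(0,\log B)\bigr)\,d\tilde\tau^S\longrightarrow c_0J_S(\vartheta)\int\Theta.$$
*Here $J_S(\vartheta)=\kappa_S^r\int\vartheta(t(x))\,d\tau^{\Sigma\cup S}$ if $\vartheta\in\mathcal X_{\Sigma\cup S}$, and $J_S(\vartheta)=0$ otherwise.*

*Proof.* By $K_v$-invariance we may assume that $\vartheta$ is unramified outside $\Sigma\cup S$. Write $|\mathfrak n|$ for the absolute norm of an ideal, and put
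$$\sigma_\alpha=\sum_{\mathfrak n}\vartheta_\alpha(\mathfrak n)|\mathfrak n|^{-1}\delta_{\log|\mathfrak n|},$$
where $\mathfrak n$ runs over the integral ideals of $F_\alpha$ prime to $\Sigma\cup S$. Comparing Euler factors by means of (1) gives
$$h_*(\vartheta\tilde\tau^S)=\sigma_0*\Pi_*\Bigl(\bigotimes_{\alpha\in\mathcal A_0}\sigma_\alpha\Bigr),$$
where the complex measure $\sigma_0$ has a finite exponential moment.

Each $\sigma_\alpha$ has uniformly bounded variation on unit intervals. By the theorems of Dedekind–Weber and Hecke, its translates from $+\infty$ converge vaguely to a multiple of Lebesgue measure. The multiple is the residue of the partial zeta function if $\vartheta_\alpha=1$, and is zero otherwise.

The part of the orthant on which $|\Pi u-s|\ll1$ is covered by $O((1+|s|)^{b-1})$ unit cubes. If $s=(0,\log B)+O(1)$, only $o((\log B)^{b-1})$ of them lie within a fixed distance of the boundary of the orthant. On the others we may use the vague convergence. This gives the upper bound and the asymptotic for $\Pi_*(\bigotimes\sigma_\alpha)$.

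Now convolve with $\sigma_0$ and use dominated convergence. When $\vartheta\in\mathcal X$, the total mass of $\sigma_0$ times the product of the residues is $J_S(\vartheta)$. ∎

## 4. Reduction to a rigidity theorem

Let $G^1=\{g\in G(\mathbb A):|t(g)|_{\mathbb A}=1\}$. The space $\Omega=G^1/G(F)$ is compact. It fibres over $[T]$, and the fibres are the $U(\mathbb A)$-orbits.

For $g\in G(\mathbb A_f)$, let $g^\natural$ be the unique element of $Ag\cap G^1$. The homomorphism $g\mapsto g^\natural$ makes $G(\mathbb A_f)$ act on $\Omega$. We write $g\xi$ and $\varphi\circ g$ for this action on points and functions.

Let $x_v$, for $v\notin\Sigma$, be independent random points whose laws are proportional to $\tau_v$. Let $g_v\in G(F_v)$ lift $x_v$ through the algebraic section, and write $h_v=h_v(x_v)$. Put $g_S=\prod_{v\in S}g_v$ and $h_S=\sum_{v\in S}h_v$.

**Definition.** A *stationary family* consists of probability measures $\nu_{S,s}$ on $\Omega$, indexed by the finite sets $S$ and by $s\in\mathbb R^{r+1}$, such that:

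* **(S1)** The map $s\mapsto\nu_{S,s}$ is Lipschitz in total variation, uniformly in $S$.
* **(S2)** The measure $\nu_{S,s}$ is $I(F_v)$-invariant for $v\in S$, and its image on $[T]$ is invariant under translation by $m$-th powers.
* **(S3)** For $S'$ disjoint from $S$, we have $\nu_{S,s}=\mathbb E\,[g_{S'}\,\nu_{S\cup S',\,s-h_{S'}}]$.

By (S2), condition (S3) does not depend on the choice of lifts.

**Theorem 5.** *Every member of a stationary family is $U(\mathbb A)$-invariant.*

*Proof of Theorem 3 from Theorem 5.*

**Step 1: limit measures.** For a finite adelic point $x$ of $V$, let $[x]$ be the translate, by a lift of $x$, of the invariant probability measure on $I(\mathbb A)/I(F)\subset\Omega$. Define measures on $\Omega\times\mathbb R^{r+1}$ by
$$\nu_S^B=(\log B)^{1-b}\int[x]\otimes\delta_{h(x)-(0,\log B)}\,d\tilde\tau^S(x).$$
Here the lift has trivial components in $\Sigma\cup S$, and $h$ is summed over the remaining places.

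By Lemma 4, every sequence $B\to\infty$ has a subsequence along which all the $\nu_S^B$ have vague limits $\nu_S$. The projection of $\nu_S$ to $\mathbb R^{r+1}$ is $c_0J_S(1)$ times Lebesgue measure. For a smooth compactly supported probability density $\Theta$, put
$$\nu_{S,s}(\varphi)=\frac1{c_0J_S(1)}\int\varphi(\xi)\Theta(s'-s)\,d\nu_S(\xi,s').$$

Property (S1) is immediate. Property (S2) follows from the definition of $[x]$ and from Lemma 4, since $m$ kills $\mathcal X$. For (S3), note that $\nu_S^B$ is the integral, against $\prod_{v\in S'}\tilde\tau_v$, of the translates of $\nu^B_{S\cup S'}$ by $(g_{S'},h_{S'})$. This identity passes to the limit by the upper bound in Lemma 4.

Theorem 5 now shows that $\nu_\varnothing$ is $U(\mathbb A)$-invariant. It is therefore determined by its image on $[T]\times\mathbb R^{r+1}$, which has density $c_0\sum_\vartheta J_\varnothing(\vartheta)\bar\vartheta$. In particular, $\nu_\varnothing^B$ converges without passing to a subsequence.

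**Step 2: unfolding.** Put $H^\Sigma=\prod_{v\notin\Sigma}H_v$. For $\Psi\in C_c(V(F_\Sigma)\times\mathbb R)$, define
$$f_B(x)=\Psi\Bigl(x_\Sigma,\log\frac{H^\Sigma(x)}B\Bigr)H^\Sigma(x)^{-a}\prod_v\mathbf 1_v(x_v),\qquad \Phi_B^\Psi(g)=(\log B)^{1-b}\sum_{x\in V(F)}f_B(gx).$$
Give $G(\mathbb A)$ the left Haar measure $dg$ defined by an invariant form and the convergence factors $(1-q_v^{-1})^{-r}$, $v\notin\Sigma$. By the product formula it descends to $G(\mathbb A)/G(F)\simeq A\times\Omega$. There it equals $\kappa_\varnothing^r$ times the product of Lebesgue measure in the logarithmic norm and the invariant probability measure on $\Omega$.

Since $I(\mathbb A)/I(F)$ has volume one, unfolding gives, for $\varphi\in C_c(G(\mathbb A)/G(F))$,
$$\int\Phi_B^\Psi\varphi\,dg=\int_{V(F_\Sigma)}\int\Psi(y,s'')\,\varphi(\tilde y\,\mathbf a(s')\,\xi)\,d\nu_\varnothing^B(\xi,s',s'')\,|\omega|_\Sigma(y).\tag{2}$$
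Here $\tilde y$ lifts $y$, and $\mathbf a(s')\in A$ has logarithmic norm $-s'$. By Step 1, $\Phi_B^\Psi\,dg$ converges vaguely to $\Phi^\Psi dg$, where
$$\Phi^\Psi(g)=c_0\sum_{\vartheta\in\mathcal X_\Sigma}\bar\vartheta(t(g))\int\vartheta(t(x))\,d\tau^\Sigma\iint\Psi(y,s'')\vartheta(t(y))\,|\omega|_\Sigma(y)\,ds''.$$

Let $\Psi_1\ge0$ be compactly supported, continuous, and equal to $1$ near the support of $\Psi$. Given $\varepsilon>0$, uniform continuity and $K_v$-invariance give
$$|\Phi_B^\Psi(g)-\Phi_B^\Psi(1)|\le\varepsilon\,\Phi_B^{\Psi_1}(g)$$
on a neighbourhood of $1$ independent of $B$. Integrating against a bump function shows that $\Phi_B^\Psi(1)\to\Phi^\Psi(1)$. Consequently, for continuous compactly supported $f$ and $\Theta$,
$$(\log B)^{1-b}\sum_{x\in\mathcal M}f(x)H(x)^{-a}\Theta\Bigl(\log\frac{H(x)}B\Bigr)\longrightarrow a\,c(f)\int_{\mathbb R}\Theta.\tag{3}$$

**Step 3: tails.** Metrize the $\mathcal O(D_\alpha)$, with canonical sections $\mathsf s_\alpha$, and put $\varrho(y)=\sum_{v\in\Sigma,\alpha}|\log\|\mathsf s_\alpha(y_v)\||$. This is a proper function on $V(F_\Sigma)$, and all its powers are $\tau_\Sigma$-integrable. Also $|h_v|\ll1+\varrho$ for $v\in\Sigma$. Since the $D_\alpha$ are $G$-stable, both $\varrho$ and these $h_v$ change by $O(1)$ under a fixed compact subset of $G(F_\Sigma)$.

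Average over a fixed neighbourhood of $1$, unfold as in (2), and apply the upper bound in Lemma 4. This gives, for all real $R$ and $u$,
$$\sum_{\substack{x\in\mathcal M,\ \varrho(x)\ge R\\|\log H(x)-u|\le1}}H(x)^{-a}\ll(1+|u|)^{b-1}\int_{\varrho\ge R-O(1)}(1+\varrho)^{b-1}d\tau_\Sigma.$$
The last integral is bounded and tends to zero as $R\to\infty$. We may therefore take $f$ bounded and continuous in (3), and approximate $\Theta(u)=e^{au}\mathbf 1_{u\le0}$. This proves Theorem 3. ∎

## 5. Preparations for Theorem 5

We prove Theorem 5 also for the quotients of $G$ by normal subgroups contained in $U$, with $I$ and the $g_v$ replaced by their images. From now on, $G$ denotes such a quotient. We retain a surjection $V\to G/I$, so (R) applies to functions on $G/I$.

We induct on $d=\dim U$, the case $d=0$ being trivial. Choose normal subgroups
$$U=U_0\supset U_1\supset\dots\supset U_d=1$$
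of $G$, with isomorphisms $\pi_j:U_{j-1}/U_j\to\mathbb G_a$. Let $\chi_j$ be the weight of $T$ on this quotient. If $\beta\in\mathcal B$ lies over $\alpha$, write $\lambda_\beta=\lambda_\alpha$ and $\mathbf h_\beta=\mathbf h_\alpha$.

Let $F'\supset F$ be a finite Galois extension of $\mathbb Q$ over which the $D_\beta$ and the finitely many objects constructed in Lemma 6 are defined. Let $\mathcal P$ be the set of sufficiently large primes that split completely in $F'$. For each $p\in\mathcal P$, fix an embedding $F'\to\mathbb Q_p$. It determines a place of $F$, also written $p$, at which every $\beta\in\mathcal B$ is a type.

### The shape of a step

Call a random $Y\in\mathbb Q_p$ *diffuse* if, for some $k\ge1$ and outside an event of probability $O(1/p)$, it lies in a fixed coset of $p^{-k}\mathbb Z_p$ and falls in each coset of $\mathbb Z_p$ with probability $O(p^{-k})$. The implied constants will depend only on the geometric data.

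Unit multiples and translates of a diffuse variable are diffuse, and so is the difference of two independent copies. There is $c_1\in(0,1)$ such that, for diffuse $Y$ and large $p$,
$$\mathbb P(|\psi_p(Y)-1|>c_1)\ge3/4.\tag{4}$$

We use the following consequence of Hensel's lemma. Suppose that $R$ is integral and analytic on the residue discs of a smooth variety, and that its reduction is a function of bounded degree with generically nonzero differential. Then $p^{-k}R$ is diffuse for every $k\ge1$, under any law of bounded density. Indeed, the critical residue discs have probability $O(1/p)$, as does each value modulo $p$. On each remaining disc, $R$ is uniformly distributed in a residue class.

**Lemma 6.** *For each $\beta\in\mathcal B$ there is a maximal torus $T_\beta\subset G_{\bar F}$ for which one of the following holds. We regard $\lambda_\beta$ as a cocharacter of $T_\beta$.*

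1. *($\beta$ is tame.) We have $I=1$, and in the decomposition $g=ut$ with $u\in U$ and $t\in T_\beta$, the map $u$ is regular at the generic point of $D_\beta$.*
2. *For some $j$ and all $p\in\mathcal P$, conditionally on type $\beta$ and outside an event of probability $O(1/p)$, the lift can be chosen so that*
$$g_p\in K_p\,n\,\lambda_\beta(p).$$
*Here $n$ is a bounded random element of $U_{j-1}(\mathbb Q_p)$, and $\pi_j(n)$ is diffuse.*

In the tame case, $g_p\in K_p\lambda_\beta(p)$ with conditional probability $1-O(1/p)$.

*Proof.* Suppose that $I\subset U_{j-1}$ and that, for some maximal torus $T_\beta$, the class $\bar u=u\bmod U_{j-1}$ is regular along $D_\beta$. This is true for $j=1$. We show that either (2) holds or the same is true with $U_j$ in place of $U_{j-1}$.

Choose a polynomial section $\sigma$ of $U\to U/U_{j-1}$, and write $u=\sigma(\bar u)u'$. On type $\beta$ we have $t=t_0\lambda_\beta(p)$ with $t_0\in T_\beta(\mathbb Z_p)$. Moreover, $\bar u$ is integral outside an event of probability $O(1/p)$. Thus $g_p\in K_pn\lambda_\beta(p)$ with $n=t_0^{-1}u't_0$.

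If $I\not\subset U_j$, changing the lift by an element of $I(\mathbb Q_p)$ changes $\pi_j(n)$ arbitrarily. Randomize the lift so that $\pi_j(n)$ is uniform in $p^{-1}\mathbb Z_p$. Then (2) holds.

Otherwise $y=\pi_j(u')$ is a function on $V$. If it has no pole along $D_\beta$, the induction continues. Suppose that it has a pole. Write $y/\chi_j=z^eR$, where $z$ is a local equation of $D_\beta$ and $R$ is a unit at its generic point. On type $\beta$, outside an event of probability $O(1/p)$, we have $z=p^{m_\alpha}\zeta$ with $\zeta$ a uniformly distributed unit, and
$$\pi_j(n)=p^{m_\alpha\operatorname{ord}_{D_\beta}y}\,\zeta^eR.$$
If $e\ne0$ or $R|_{D_\beta}$ is nonconstant, then $\zeta^eR$ reduces to a nonconstant function on $\mathbb G_m\times D_\beta$. Hence (2) holds.

In the remaining case, $y/\chi_j$ restricts to a constant $c\neq0$ on $D_\beta$. Conjugate $T_\beta$ by an element $n_0\in U_{j-1}(\bar F)$ with $\pi_j(n_0)=-c$. This preserves $\bar u$ and replaces $y$ by $y-c\chi_j+c$. The new function has strictly larger order than $\chi_j$ along $D_\beta$. So either it is regular, or it falls under the case $e\ne0$. ∎

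### Test functions

Let $Z$ be the centre of $U$, and let $\widetilde\Omega=G^1/U(F)$. The group $T(F)$ acts on $\widetilde\Omega$ on the right, with quotient $\Omega$. For $\varphi\in C_c(\widetilde\Omega)$ and a measure $\nu$ on $\Omega$, write $\nu(\varphi)$ for the integral of the periodization $\sum_{\gamma\in T(F)}\varphi(\cdot\,\gamma)$.

Let $\varphi^U(\xi)$ and $[\varphi](\xi)$ be the mean and the $L^2$-norm of $\varphi$ on the orbit $U(\mathbb A)\xi$. Both operations commute with the action of $G(\mathbb A_f)$.

For an $F$-linear form $\ell$ on $Z$, a *test function of frequency $\ell$* is a function $\varphi\in C_c(\widetilde\Omega)$ that is invariant under a compact open subgroup of $G(\mathbb A_f)$ and satisfies
$$\varphi(\xi z)=\psi(\ell(z))\varphi(\xi)\qquad(z\in Z(\mathbb A)).$$
The periodizations of test functions span a dense subspace of $C(\Omega)$. It therefore suffices to prove $\nu_{S,s}(\varphi)=\nu_{S,s}(\varphi^U)$ for test functions.

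If $N\subset Z$ is a $T$-stable line, the induction hypothesis for $G/N$ gives
$$\nu_{S,s}(\varphi)=\nu_{S,s}(\varphi^U)\quad\text{for all }N(\mathbb A)\text{-invariant }\varphi\in C_c(\widetilde\Omega).\tag{5}$$
We may thus fix a frequency $\ell$ that vanishes on no such line. This forces all weight spaces of $Z$ to be lines. Our goal is now
$$\nu_{S,s}(\varphi)=0\quad\text{for all test functions of frequency }\ell.\tag{6}$$

Let $C_\ell\ge0$ be the least constant such that $|\nu_{S,s}(\varphi)|\le C_\ell\,\nu_{S,s}([\varphi])$ for all $S$, $s$ and all these $\varphi$. Applying (5) to $|\varphi|$ shows that $C_\ell\le1$.

**Lemma 7.** *There is $c>0$ with the following property. Let $\varphi$ be a test function of frequency $\ell$, and let $p\in\mathcal P$ be large in terms of $\varphi$. Let $n$ be a bounded random element of $U_{j-1}(\mathbb Q_p)$ with $\pi_j(n)$ diffuse, and put $\mathsf P\varphi=\mathbb E(\varphi\circ n)$. Then*
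$$\nu([\mathsf P\varphi])\le(1-c)\,\nu([\varphi])$$
*for every probability measure $\nu$ whose image on $[T]$ is invariant under $m$-th powers.*

*Proof.* For large $p$, the function $\varphi$ is $K_p$-invariant and is supported where $t_p\in T(\mathbb Z_p)$. For $u\in U(\mathbb Q_p)$, let $\mathsf d_t(u)$ be the $L^2$-norm of $\varphi\circ u-\varphi$ on the fibre over $t$. This function of $u$ is symmetric and subadditive, and vanishes on $U(\mathbb Z_p)$. In particular, $\mathsf d_t([k,u])\le2\mathsf d_t(u)$ for $k\in U(\mathbb Z_p)$. For central $z$,
$$\mathsf d_t(z)=|\psi_p(\ell(t_p^{-1}zt_p))-1|\,[\varphi].$$

Call $z\in Z(\mathbb Q_p)$ *good* if the first factor on the right exceeds $c_1$ for at least three quarters of the $t_p$ in each coset of $T(\mathbb Z_p)^m$ in $T(\mathbb Z_p)$. We have
$$\ell(t_p^{-1}zt_p)=\sum_\chi\chi(t_p)^{-1}\ell(z_\chi),$$
and $\ell$ is nonzero on each weight line. By (4), $z$ is good whenever some component $z_\chi$ with $\chi\neq1$ is nonintegral.

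If the fixed subspace $Z^T$ is contained in $U_{j-1}$ but not in $U_j$, write $\ell=\ell_0\pi_j$ on $Z^T$. Otherwise put $\ell_0=1$.

*Claim. If $u\in U_{j-1}(\mathbb Q_p)$ and $|\psi_p(\ell_0\pi_j(u))-1|>c_1$, there is a good $z$ with $\mathsf d_t(z)\le2^d\mathsf d_t(u)$ for all $t$.*

Suppose first that $u=zk$, with $z$ central and $k$ integral. Then $\mathsf d_t(z)=\mathsf d_t(u)$. Either $z$ is good by the criterion above, or we may take $z\in Z^T(\mathbb Q_p)$. In the latter case, $z$ is integral modulo $U_{j-1}$ and nonintegral modulo $U_j$. This forces $Z^T\subset U_{j-1}$ and $Z^T\not\subset U_j$. Hence $\ell(z)\equiv\ell_0\pi_j(u)\bmod\mathbb Z_p$, and $z$ is good.

Suppose next that $u\notin Z(\mathbb Q_p)U(\mathbb Z_p)$. Let $Z_i$ be the upper central series of $U$. For $i\ge2$, the commutator map
$$Z_i/Z_{i-1}\to\operatorname{Hom}(U^{\mathrm{ab}},Z_{i-1}/Z_{i-2})$$
is injective, and remains so modulo large primes. Take the least $i$ with $u\in Z_i(\mathbb Q_p)U(\mathbb Z_p)$, remove the integral factor, and take $i-2$ suitable commutators with integral elements. We obtain $u'\in Z_2(\mathbb Q_p)$ with $\mathsf d_t(u')\le2^{d-1}\mathsf d_t(u)$, and an integral $k$ for which $[k,u']$ is nonintegral.

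Some power $[k,u']^e=[k^e,u']$ is good. Indeed, either $e=1$ works by the criterion above, or we raise a nontrivial root of unity to a power far from $1$. This proves the claim.

If $n'$ is an independent copy of $n$, then
$$[\mathsf P\varphi]^2=[\varphi]^2-\tfrac12\mathbb E\,\mathsf d_t(nn'^{-1})^2.$$
By (4), the claim applies to $nn'^{-1}$ with probability at least $3/4$. Average over a $T(\mathbb Z_p)^m$-orbit, on which $[\varphi]$ is constant, and apply Cauchy–Schwarz. ∎

### Conditioning on one prime

Fix $\beta$, $S$ and $s$. Let $\mathcal Q_i$ be disjoint finite subsets of $\mathcal P\setminus S$. Let $\mathcal E_i$ be the event that one place of $\mathcal Q_i$ has type $\beta$ and all the others have type $0$. For a bounded Borel function $\varphi$ on $\Omega$,
$$\sum_i\mathbb P(\mathcal E_i)\,\Bigl|\mathbb E\bigl[\nu_{S\cup\mathcal Q_i,\,s-h_{\mathcal Q_i}}(\varphi\circ g_{\mathcal Q_i})\bigm|\mathcal E_i\bigr]-\nu_{S,s}(\varphi)\Bigr|^2\le\|\varphi\|_\infty^2.\tag{7}$$
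To see this, let $S'$ be a finite union of the $\mathcal Q_i$. Apply Bessel's inequality to the random variable $\nu_{S\cup S',s-h_{S'}}(\varphi\circ g_{S'})$ and the orthogonal variables $\mathbf 1_{\mathcal E_i}-\mathbb P(\mathcal E_i)$. Property (S3) identifies the expectations.

Now take the blocks $\mathcal Q=\mathcal P\cap[i^3,(i+1)^3)$ that have at least $i$ elements. The discarded primes have a convergent reciprocal sum, so $\sum\mathbb P(\mathcal E_i)=\infty$. Within a block, $\log p$ varies by $O(1/i)$.

Consider finitely many bounded Borel functions $\varphi$, each $K_p$-invariant for large $p$. By (7) and (S1), there is a sequence of blocks along which all of them satisfy
$$\nu_{S,s}(\varphi)=\sum_{p\in\mathcal Q}c_p\,\mathbb E_\beta\,\nu'(\varphi\circ g_p)+o(1),\qquad \nu'=\nu_{S\cup\mathcal Q,\,s-\mathbf h_\beta\log i^3}.\tag{8}$$
Here $\mathbb E_\beta$ denotes expectation conditional on type $\beta$, and the weights satisfy $c_p\asymp1/|\mathcal Q|$ and $\sum c_p=1$.

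## 6. The first two cases

Fix a $T$-stable line $N\subset Z$, of weight $\chi$. We distinguish three cases.

* **A.** Some $\beta$ satisfies Lemma 6(2).
* **B.** For some $\beta$ and $j$, we have $\langle\chi,\lambda_\beta\rangle\ge0$ and $\langle\chi_j,\lambda_\beta\rangle<0$.
* **C.** Neither A nor B holds.

In cases A and B, let $\varphi$ be a test function of frequency $\ell$, and apply (8) to $\varphi$ and $[\varphi]$. We claim that
$$\nu_{S,s}(\varphi)=\sum_{p\in\mathcal Q}c_p\,\mathbb E_\beta\,\nu'\bigl((\mathsf P_p\varphi)\circ\hat g_p\bigr)+o(1),\tag{9}$$
where $\mathsf P_p$ is an operator as in Lemma 7, and $\hat g_p$ has the same image as $g_p$ in $T(\mathbb Q_p)/T(\mathbb Z_p)$.

In case A this follows from Lemma 6, with $\hat g_p=\lambda_\beta(p)$.

In case B, fix the $g_p$ and take $\hat g_p=g_p$. Let $k_p$ be Haar distributed in $U_{j-1}(\mathbb Z_p)$, and define $\mathsf P_p$ using $n=g_pk_pg_p^{-1}$. Then $\pi_j(n)$ is uniform in $p^{\langle\chi_j,\lambda_\beta\rangle}\mathbb Z_p$, so it is diffuse. We must show that inserting $k_p$ has a negligible effect.

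Choose $\gamma_p\in T(F)$ such that $t(g_p^\natural)\gamma_p^{-1}$ lies in a fixed compact set, and put
$$\varphi_p(\xi)=\varphi(g_p\xi\gamma_p^{-1})-\mathbb E\,\varphi(g_pk_p\xi\gamma_p^{-1}).$$
Right translation by $\gamma_p$ does not change periodizations. So we need $\nu'(\sum c_p\varphi_p)=o(1)$, uniformly in the $g_p$.

The $\varphi_p$ are uniformly bounded and have support in a fixed compact set. They satisfy
$$\varphi_p(\xi z)=\psi(\chi(\gamma_p)\ell(z))\,\varphi_p(\xi)\qquad(z\in N(\mathbb A)).$$
Put $R(\xi)=\sup_{z\in N(\mathbb A)}|\sum_pc_p\varphi_p(\xi z)|$. By (5),
$$\Bigl|\nu'\Bigl(\sum c_p\varphi_p\Bigr)\Bigr|\le\nu'(R)=\nu'(R^U)\ll\sup R^U.$$

We bound $R^U$ by the argument of Salem and Zygmund for random trigonometric polynomials. Replace $\xi$ by $(\prod_pk_p)\xi$, with the $k_p$ independent. This does not change the mean over a $U(\mathbb A)$-orbit. Each $\varphi_p$ depends only on its own $k_p$, so the summands become independent with mean zero.

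Since $\langle\chi,\lambda_\beta\rangle\ge0$, the numbers $\chi(\gamma_p)$ lie in a fixed fractional ideal. Their conjugates have size $i^{O(1)}$. The supremum defining $R$ can therefore be restricted to $i^{O(1)}$ values of $z$, with error $O(1/i)$. Hoeffding's inequality and a union bound give
$$R^U\ll\Bigl(\frac{\log i}{|\mathcal Q|}\Bigr)^{1/2}+\frac1i=o(1).$$
This proves (9).

The functions $(\mathsf P_p\varphi)\circ\hat g_p$ are test functions of frequency $\ell$. Using (9), the definition of $C_\ell$, Lemma 7, and (8) for $[\varphi]$, we obtain
$$|\nu_{S,s}(\varphi)|\le C_\ell(1-c)\sum_pc_p\,\mathbb E_\beta\,\nu'([\varphi]\circ g_p)+o(1)=C_\ell(1-c)\,\nu_{S,s}([\varphi])+o(1).$$
Hence $C_\ell\le(1-c)C_\ell$. So $C_\ell=0$, which proves (6) in cases A and B.

## 7. The third case

In case C every $\beta$ is tame, and $I=1$. A homomorphism $G\to\mathbb G_a$ vanishes on each $T_\beta$, so it is regular along each $D_\beta$. By (R), it is zero. Thus all weights of $U^{\mathrm{ab}}$ are nontrivial.

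In particular, some $\lambda_\beta$ is negative on some weight of $U$. Since B fails, $\chi\ne1$. Choose $\alpha\in\mathcal A_0$ with $\langle\chi,\lambda_\alpha\rangle>0$, and write $\lambda=\lambda_\alpha$, regarded as a cocharacter of $T$. Since B fails, $\lambda$ is nonnegative on every weight of $U$. Hence
$$G=G_0\ltimes W,\qquad N\subset W,$$
where $G_0$ is the centralizer of $\lambda$, and $\operatorname{Lie}W$ is the sum of the positive weight spaces of $\lambda$.

For $\beta$ over $\alpha$, write $T_\beta=u_0Tu_0^{-1}$ with $u_0\in U(\bar F)$. Then
$$u\cdot u_0tu_0^{-1}=\bigl(uu_0\cdot tu_0^{-1}t^{-1}\bigr)\,t,$$
and the factor in parentheses is regular along $D_\beta$. Consequently, at every large place $v$ and conditionally on a type over $\alpha$,
$$g_v\in K_v\lambda(\varpi_v)\quad\text{with probability }1-O(1/q_v),\tag{10}$$
where $\varpi_v$ is a uniformizer.

The steps over $\alpha$ will produce polynomial orbits on a nilmanifold. The other steps will prevent concentration on the starting points whose orbits fail to equidistribute.

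Define the *reduced walk* by $(g'_v,h'_v)=(g_v,h_v)$ if $x_v$ has a nonzero type not lying over $\alpha$, and $(g'_v,h'_v)=(1,0)$ otherwise. A *reduced family* is a family of probability measures satisfying (S1) and (S3) for this walk, possibly after finitely many places are excluded. Formulas (7) and (8) hold for reduced families whenever $\beta$ does not lie over $\alpha$.

### Non-concentration

Use boldface for Weil restriction from $F$ to $\mathbb Q$.

**Lemma 8.** *Let $\nu_{S,s}$ be a reduced family. Let $f\in\mathbb Q[\mathbf G]$ be nonconstant and left $\mathbf T$-invariant, and let $\theta\in\mathbb R$. Then the set of points of $\Omega$ having a representative $g\in G^1$ with $f(g_\infty)=\theta$ is null for every $\nu_{\varnothing,s}$.*

*Proof.* The right $G(F)$-translates of $f$ span a finite-dimensional rational representation $\mathcal L$ of $\mathbf G$. Let $\mathbf G$ act trivially on $\mathbb Q$, and put
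$$\mathcal R(g)=\{(f',c)\in\mathcal L\oplus\mathbb Q:f'(g_\infty)=c\theta\}.$$
This rational subspace satisfies $\mathcal R(g\gamma)=\gamma^{-1}\mathcal R(g)$ for $\gamma\in G(F)$. It is unchanged by the action of $G(\mathbb A_f)$ on $g$. If $f(g_\infty)=\theta$, then $\mathcal R(g)$ is not $\mathbf G$-stable, since $f$ is nonconstant.

There are countably many rational subspaces. It therefore suffices to fix one, $\mathcal R_0$, with proper stabilizer $\mathbf P\subset\mathbf G$, and to show that
$$\Xi=\{gG(F):\mathcal R(g)=\mathcal R_0\}$$
is null. This Borel set is $G(\mathbb A_f)$-stable. The rule $gG(F)\mapsto g_f\mathbf P(\mathbb Q)$, for $\mathcal R(g)=\mathcal R_0$, is well defined and equivariant on $\Xi$.

**First suppose that $\mathbf P\mathbf U\ne\mathbf G$.** Then $\mathbf P$ is killed by a nontrivial character $\prod_\sigma\sigma\circ\chi_\sigma$, where $\sigma$ runs over the embeddings $F\to F'$ and $\chi_\sigma\in X^*(T)$. Taking ideals gives a homomorphism $\mathfrak a$ from $G(\mathbb A_f)$ to the fractional ideals of $F'$. It induces a map on $\Xi$ with $\mathfrak a(g\xi)=\mathfrak a(g)\mathfrak a(\xi)$.

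Some $\chi_\sigma$ is nontrivial, and it takes both signs on the $\lambda_\beta$. So it pairs nontrivially with some $\lambda_\beta$ with $\beta$ not over $\alpha$. As $p$ splits completely, on type $\beta$ the ideal $\mathfrak a(g_p)$ is a fixed nontrivial ideal supported above $p$. These ideals are distinct for distinct $p$. For any ideal $\mathfrak a_0$, formula (8) gives
$$\nu_{\varnothing,s}(\mathfrak a=\mathfrak a_0)=\sum_pc_p\,\nu'\bigl(\mathfrak a=\mathfrak a_0\,\mathfrak a(g_p)^{-1}\bigr)+o(1)\le\max_p c_p+o(1).$$
The right side tends to zero. Hence $\Xi$ is null.

**Now suppose that $\mathbf P\mathbf U=\mathbf G$.** The image of $\mathbf P\cap\mathbf U$ in $\mathbf U^{\mathrm{ab}}$ is a proper $\mathbf T$-stable subspace. The weights $\chi'$ of $U^{\mathrm{ab}}$ are nontrivial, so the characters $\sigma\circ\chi'$ of $\mathbf T$ are pairwise distinct. The subspace is therefore a sum of $F$-subspaces of the weight spaces.

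Choose a nonzero $F$-linear form on one weight space, of weight $\chi'$, that kills this subspace. It defines an affine action of $G$ on the line, with linear part $\chi'$. The image of $\mathbf P$ in the Weil restriction of $\mathbb G_a\rtimes T$ is a maximal torus. Thus $\mathbf P(\mathbb Q)$ fixes a point of $F$, and we obtain an equivariant map
$$y:\Xi\to\mathbb A_f.$$

Let $o_\beta$ be the fixed point of $T_\beta$ on the line. For any point $o'$ of the line, tameness shows that $g\mapsto g\cdot o'$ has a pole along $D_\beta$ exactly when $\langle\chi',\lambda_\beta\rangle<0$ and $o'\ne o_\beta$. Applying (R) twice, we find $\beta,\beta'$ with
$$\langle\chi',\lambda_\beta\rangle<0,\qquad\langle\chi',\lambda_{\beta'}\rangle<0,\qquad o_\beta\ne o_{\beta'}.$$
Neither lies over $\alpha$.

Fix an integer $q\ge1$, and let $\mathcal C=\{\xi\in\Xi:y(\xi)\in q^{-1}\widehat{\mathcal O}_F\}$. These sets exhaust $\Xi$. For large $p$, the set $\mathcal C$ is $K_p$-stable. The sets $\lambda_\beta(p)^{-1}\mathcal C$ and $\lambda_{\beta'}(p)^{-1}\mathcal C$ are disjoint subsets of $\mathcal C$, because on them $y_p$ reduces to $o_\beta$ and to $o_{\beta'}$ respectively. Put
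$$\mathsf m(s)=\nu_{\varnothing,s}(\mathcal C),\qquad\mathsf m_{p,\beta}(s)=\nu_{\{p\},\,s-\mathbf h_\beta\log p}(\lambda_\beta(p)^{-1}\mathcal C).$$
These are bounded Lipschitz functions. Formula (7), with singleton blocks, gives
$$\sum_{p\in\mathcal P}p^{-1}|\mathsf m_{p,\beta}(s)-\mathsf m(s)|^2\ll1\tag{11}$$
uniformly in $s$, and similarly for $\beta'$. The reduced step at $p$ is trivial with probability $1-O(1/p)$. So disjointness gives
$$\mathsf m_{p,\beta}(s+\mathbf h_\beta\log p)+\mathsf m_{p,\beta'}(s+\mathbf h_{\beta'}\log p)\le\mathsf m(s)+O(1/p).\tag{12}$$

Let $\operatorname{avg}_{p\le Y}$ denote the average over $\mathcal P$ with weights proportional to $1/p$. Fix $s_0$. For bounded Lipschitz functions $\phi$, define a mean by taking a limit along an ultrafilter:
$$\mathfrak M(\phi)=\lim_{Y\to\infty}\operatorname{avg}_{p,p'\le Y}\phi(s_0-\mathbf h_\beta\log p-\mathbf h_{\beta'}\log p').$$
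By the prime ideal theorem, $\log p$ is asymptotically distributed according to $du/u$. Hence $\mathfrak M$ is invariant under translation by $\mathbb R\mathbf h_\beta+\mathbb R\mathbf h_{\beta'}$.

Apply $\mathfrak M$ to the partial sums in (11). This gives a sequence of primes along which both $\mathfrak M(\mathsf m_{p,\beta})$ and $\mathfrak M(\mathsf m_{p,\beta'})$ tend to $\mathfrak M(\mathsf m)$. Then (12) gives $2\mathfrak M(\mathsf m)\le\mathfrak M(\mathsf m)$, so $\mathfrak M(\mathsf m)=0$.

On the other hand, (11), Cauchy–Schwarz and (12) give
$$\mathsf m(s)\le\operatorname{avg}_{p\le Y}\mathsf m(s-\mathbf h_\beta\log p)+o(1)$$
uniformly in $s$, and similarly for $\beta'$. Applying both inequalities yields $\mathsf m(s_0)\le\mathfrak M(\mathsf m)=0$. ∎

### Separating the steps over $\alpha$

Let $\varphi$ now denote the periodization of a test function of frequency $\ell$, normalized so that $|\varphi|\le1$. It has mean zero on every $N(\mathbb A)$-orbit. Fix $S$, and take $Y_0$ large in terms of $S$ and $\varphi$. Put $S_Y=\{v:Y_0<q_v\le Y\}$. For $S'\subset S_Y$, define
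$$\nu^Y_{S',s}=\mathbb E\bigl[g'_{S_Y\setminus S'}\,\nu_{S\cup S_Y,\ s-h'_{S_Y\setminus S'}}\bigr].$$
These measures satisfy the axioms of a reduced family within $S_Y$.

Form a random ideal $\mathfrak n$ of $F_\alpha$, independent of the reduced walk, as follows. Include each prime $\mathfrak p$ of relative degree one above $S_Y$ independently, with probability $1/(|\mathfrak p|+1)$. For any integral ideal $\mathfrak n$, let $\lambda(\mathfrak n)$ be the value of $\lambda$ at the product of uniformizers representing $N_{F_\alpha/F}\mathfrak n$.

Compare the original step at $v$ with the product of the $v$-component of $\lambda(\mathfrak n)$ and the reduced step. By (1) and (10), the resulting laws of $(K_vg_v,h_v)$ differ by $O(q_v^{-1-\delta})$ in total variation. Thus (S3) gives
$$\nu_{S,s}(\varphi)=\mathbb E\,\nu^Y_{\varnothing,\ s-\mathbf h_\alpha\log|\mathfrak n|}(\varphi\circ\lambda(\mathfrak n))+O(Y_0^{-\delta}).\tag{13}$$

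**Lemma 9.** *For fixed $Y_0$, uniformly in $s$,*
$$\mathcal J(Y,s,R):=\frac1R\sum_{|\mathfrak n|\le R}\bigl|\nu^Y_{\varnothing,s}(\varphi\circ\lambda(\mathfrak n))\bigr|\longrightarrow0\qquad(Y,R\to\infty).$$

We use the following form of [GT, Theorem 2.9].

> Fix a compact nilmanifold of a connected, simply connected nilpotent Lie group, a rational filtration, a compact family of continuous functions of mean zero, and $\varepsilon>0$. There are a constant $C$ and a finite set of nontrivial horizontal characters with the following property. Suppose that a polynomial sequence $(\mathbf g(k))_{1\le k\le P}$, adapted to the filtration, gives one of these functions an average of modulus greater than $\varepsilon$. Then, for one of these characters $\eta$, every nonconstant coefficient of $\eta\circ\mathbf g$ in the basis $\binom kj$ is within $C/P$ of an integer.

*Proof of Lemma 9.* Take sequences $Y_i,R_i\to\infty$ and $s_i$. By (S1) and Arzelà–Ascoli, we may assume that $\nu^{Y_i}_{S',s_i+s}$ converges weakly for all $S'$ and $s$. The limit is a reduced family. In particular, Lemma 8 applies to the weak limit $\nu^*$ of $\nu_i=\nu^{Y_i}_{\varnothing,s_i}$.

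Put $d_0=[F_\alpha:\mathbb Q]$, $d_1=[F_\alpha:F]$ and $Q=N_{F_\alpha/F}$. For each $\mathfrak n$, choose $x\in\mathcal O_{F_\alpha}$ such that $(x)\mathfrak n^{-1}$ lies in a fixed finite set of ideals and all conjugates of $x$ have size $\asymp|\mathfrak n|^{1/d_0}$. Then
$$\lambda(\mathfrak n)^\natural=t_0\,\lambda(Q(x)),$$
where $\lambda(Q(x))\in T(F)$ and $t_0$ lies in a fixed compact subset of $T(\mathbb A)\cap G^1$. Each $x$ arises boundedly often. In an integral basis beginning with $1$, its coordinates $(x_1,\dots,x_{d_0})$ lie in a box of side $P_i\asymp R_i^{1/d_0}$.

For $n\in F$, let $w\mapsto w^{[n]}$ be the endomorphism of $W$ that multiplies the $\lambda$-weight $j$ part of $\operatorname{Lie}W$ by $n^j$. By strong approximation, $\Omega$ is covered by the products $g_0w_fw$ from a compact set $\mathcal K$ of triples
$$g_0\in G_0(\mathbb A)\cap G^1,\qquad w_f\in K_W,\qquad w\in W(F_\infty).$$
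Here we choose the compact set of $g_0$ first. We then choose a compact open subgroup $K_W\subset W(\mathbb A_f)$, stable under $w\mapsto w^{[n]}$ for $n\in\mathcal O_F$, so small that all its conjugates by the elements $t_0g_0$ fix $\varphi$.

Let $\Gamma=W(F)\cap K_W$. The functions $\varphi_{t_0g_0}(w\Gamma)=\varphi(t_0g_0wG(F))$ form a compact family on the nilmanifold $W(F_\infty)/\Gamma$. They have mean zero, because $N\subset W$. For nonzero $n\in\mathcal O_F$,
$$\varphi\bigl(t_0\lambda(n)g_0w_fw\,G(F)\bigr)=\varphi_{t_0g_0}(w^{[n]}\Gamma).$$

Lift the $\nu_i$ to probability measures $\tilde\nu_i$ on $\mathcal K$, and pass to a subsequence with limit $\tilde\nu^*$. By uniform continuity, $t_0$ can be restricted to a finite net. By Cauchy–Schwarz, it then suffices to prove, for each fixed $t_0$, that
$$\iint\operatorname{avg}_{x\in\text{box}}\ \varphi_{t_0g_0}(w^{[Q(x)]}\Gamma)\,\overline{\varphi_{t_0g_0'}(w'^{[Q(x)]}\Gamma)}\ d\tilde\nu_i\,d\tilde\nu_i\longrightarrow0.\tag{14}$$

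Fix $x_2,\dots,x_{d_0}$. Then $Q(x)$ is a monic polynomial of degree $d_1$ in $x_1$. Therefore
$$x_1\mapsto(w^{[Q(x)]},w'^{[Q(x)]})$$
is a polynomial sequence in $W(F_\infty)^2$. It is adapted to the rational filtration whose $k$-th term consists of the weights $j\ge k/d_1$.

In logarithmic coordinates, a horizontal character is a rational linear form $\sum_j\eta_j$, decomposed by weights. Let $j$ be maximal with $\eta_j\ne0$. The coefficient of $\binom{x_1}{jd_1}$ along our sequence is
$$(jd_1)!\,\eta_j(\log w,\log w').$$
It does not depend on $x_2,\dots,x_{d_0}$, or on translating the range of $x_1$.

By the theorem of Green and Tao, the inner average in (14) has modulus at most $\varepsilon$, unless one of finitely many nonzero rational linear forms $\eta'(\log w)+\eta''(\log w')$ is within $O(1/P_i)$ of an integer. These conditions are closed. The upper limit of the modulus in (14) is therefore at most $\varepsilon$ plus the $\tilde\nu^*\otimes\tilde\nu^*$-measure of finitely many sets
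$$\{\eta'(\log w)+\eta''(\log w')\in\mathbb Z\}.$$
By symmetry, assume that $\eta'\ne0$. The function $g_0w\mapsto\eta'(\log w)$ is a nonconstant, left $\mathbf T$-invariant element of $\mathbb Q[\mathbf G]$. By Lemma 8 and Fubini, each of these sets is null. This proves (14). ∎

### End of the proof

Mertens' estimates for $F_\alpha$ give
$$\mathbb P(\mathfrak n=\mathfrak n_0)\ll_{Y_0}\frac1{|\mathfrak n_0|\log Y},\qquad\mathbb E\log|\mathfrak n|\ll\log Y.$$
Fix $\varepsilon\in(0,1)$. In (13), discard the event $|\mathfrak n|>Y^{1/\varepsilon}$, which has probability $O(\varepsilon)$. Divide the remaining norms into $O(\varepsilon^{-2}\log Y)$ intervals $(e^{-\varepsilon}R,R]$.

On each interval, replace $\log|\mathfrak n|$ by $\log R$ in the parameter of the measure. By (S1), the total error is $O(\varepsilon)$. Each interval then contributes
$$O_{Y_0}\bigl(\mathcal J(Y,s-\mathbf h_\alpha\log R,R)/\log Y\bigr).$$
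Since $\mathcal J$ is bounded, Lemma 9 shows that the sum of these contributions tends to zero as $Y\to\infty$. Therefore
$$|\nu_{S,s}(\varphi)|\ll\varepsilon+Y_0^{-\delta}.$$
Letting $\varepsilon\to0$ and $Y_0\to\infty$ proves (6) in case C. This completes the induction, and proves Theorems 5, 3 and 1. ∎
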